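\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\YY}{\mathcal Y}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathfrak M}
\newcommand{\s}{\mathfrak s}
\newcommand{\y}{\mathbf y}
\newcommand{\den}{\operatorname{den}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Integral points on the surfaces $ax^2+by^4+cz^4=k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a,b,c$ be non-zero integers of mixed sign. The affine surfaces $ax^2+by^4+cz^4=k$ are the degree two counterparts of $x^3+y^3+z^3=k$. We prove unconditionally that they satisfy the integral Hasse principle for almost all $k$, and that the number of solutions tends to infinity for almost all locally soluble $k$. The exceptional set can be infinite.
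\end{abstract}
\maketitle

\section{Introduction}

A diagonal polynomial is called \emph{critical} if the reciprocals of its exponents add up to $1$. Its values on a large box are then about as numerous as the integers in their range, and it is difficult to say which integers occur. Call $k$ \emph{admissible} for a polynomial if it is a value over $\Z_p$ for every prime $p$. An admissible $k$ which is not a value over $\Z$ is a \emph{Hasse failure}.

The best known case is $x^3+y^3+z^3$, for which no Hasse failures are expected \cite{HB92}. That they have density zero is known only under unproved hypotheses (Diaconu \cite{Dia}, Wang \cite{Wan}; see \cite{BGW} for function fields). Ghosh and Sarnak \cite{GS} proved the density zero statement for the Markoff cubic $x^2+y^2+z^2-xyz$. Its curve at infinity is a triangle, and fixing one variable leaves a binary quadratic form.

We study the critical polynomials
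\begin{equation}\label{F}
F(x,y,z)=ax^2+by^4+cz^4,\qquad a,b,c\in\Z\setminus\{0\}.
\end{equation}
For $k\ne0$ the surface $F=k$ is a del Pezzo surface of degree two with a smooth curve of genus one removed. As with three cubes, fixing a variable leaves a curve of genus one.

Hooley \cite{Hoo79} applied his $\Delta$-function to the mean square of the number of representations by $x^2+y^4+z^4$. His bound was improved and extended in \cite{Ten,Rob,KT,BT}. The strongest result in the literature known to us, due to de la Bret\`eche and Tenenbaum \cite{BT} and stated for positive coefficients, is that $\gg K(\log\log K)^{-5/2}$ integers up to $K$ are represented. These works give upper bounds for a mean square. To reach almost all $k$ one needs an asymptotic formula, and we obtain one for a weighted count when the signs are mixed. In that case the admissible $k$'s include an arithmetic progression (Section \ref{local}).

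\begin{theorem}\label{main}\
\begin{enumerate}[wide,labelindent=0pt,label=(\roman*).]
\item For every prime $t\equiv5\pmod 8$, the integer $-t^2$ is a Hasse failure for $x^2+4y^4-z^4$.
\item Let $F$ be as in \eqref{F}, with $a,b,c$ not all of the same sign. Then
\[
\#\{|k|\le K:\ k\text{ is a Hasse failure for }F\}=o(K).
\]
More precisely, for each $\ve>0$, all but $o(K)$ of the admissible $|k|\le K$ have at least $(\log\log K)^{1-\ve}$ representations by $F$ in positive integers.
\end{enumerate}
\end{theorem}

\begin{remark}\
\begin{enumerate}[wide,labelindent=0pt,label=(\alph*).]
\item Part (ii) applies for instance to $x^2+y^4-z^4$ and $x^2-y^4-z^4$. We do not prove that a typical admissible $k$ has infinitely many representations. Part (i) is an elementary factorization argument, of the kind found in \cite{JK}.

\item We count solutions in a long cusp along $F=0$, and compare the count in mean square with a finite product of local densities. This scheme is used in \cite{GS} and \cite{Dia}. Here it leads to counting divisors of $G=by_1^4+cy_2^4-by_3^4-cy_4^4$ near $|G|^{1/2}$, and the work lies in evaluating that count.

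\item Section \ref{weyl} shows that $G$ is equidistributed to moduli almost as large as $|G|^{1/2}$, provided the $y_i$ have prime factors of prescribed sizes. Extracting such factors from a Weyl sum is familiar from Waring's problem \cite{BW,CD}. We average over the resulting dilations using Dirichlet characters, counting the exceptional characters by Linnik's device of applying the large sieve to a power of a prime sum. We control large values by using the sparseness of fourth powers modulo a product of small primes.

\item The remaining divisors are sorted by their numbers of prime factors, as in Hooley \cite{Hoo57}. Atypical ones are negligible. If a divisor and its complement are both typical, then $G$ has so many divisors that the range under study can be moved to smaller moduli. The moment calculation behind this (Appendix \ref{app}) is in the style of \cite{MT,FGK}.
\end{enumerate}
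\end{remark}

\begin{notation}
Implied constants may depend on $F$, and $C$ is a positive constant that may change from line to line. We write $\den\alpha$ for the denominator of $\alpha\in\mathbb Q/\Z$, and $q\sim Q$ for $Q<q\le2Q$. The mean value of $e(\alpha x^j)$ over $x\in\Z$ is $\s_j(\alpha)$. By \cite[Theorem 4.2, Lemma 4.3]{Vau},
\begin{equation}\label{gauss}
\s_j(\alpha)\ll(\den\alpha)^{-1/j},\qquad \s_j(\alpha)\ll p^{-1/2}\ \text{ if }\den\alpha=p\text{ is prime}.
\end{equation}
With $K$ large, put $B=K^{1/4}$, $\LL=\log K$, $\ell=\log\LL$ and
\[
T=e^{\ell/(\log\ell)^5},\quad E=e^{\ell/(\log \ell)^4},\quad Y=e^{\ell/(\log \ell)^2},\quad D=B^2/Y.
\]
In the list $\ell,T,E,Y,\LL$, any fixed power of one term is eventually smaller than the next.
\end{notation}

\section{Preliminary counts}

\begin{lemma}\label{counts}
Let $G(\y)=by_1^4+cy_2^4-by_3^4-cy_4^4$, with $\y$ running over $[1,X]^4\cap\Z^4$ and $X\ge16$.
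\begin{enumerate}[wide,labelindent=0pt,label=(\alph*).]
\item $\#\{\y:d\mid G\}\ll X^4\tau(d)/d$ for $d\ll X$. The density of $\y$ with $p\mid G$ is $p^{-1}+O(p^{-2})$.
\item $\sum_{G\ne0}\tau(|G|)^2\ll X^4(\log X)^C$.
\item There are $O(X^2)$ zeros of $G$. For all but $O(X^{9/5})$ of them, the four terms of $G$ cancel in pairs.
\item If $b=c=1$ and $0<Q\le X^2$, then $\sum_{q\sim Q}\#\{\y:q\mid G\}\ll X^4(\log\log X)^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density of $\y$ with $d\mid G$ is $d^{-1}\sum_{d\alpha=0}|\s_4(b\alpha)\s_4(c\alpha)|^2$, so (a) follows from \eqref{gauss}. Every $n$ has a divisor $d\le n^{1/5}$ with $\tau(n)\ll\tau(d)^C$ \cite{Lan}, which gives (b). A smooth quartic surface has $O(X^{16/9+\ve})$ rational points of height at most $X$ off its lines \cite[Theorem 11]{HB02}. On the lines of $G=0$ the terms cancel in pairs, and (c) follows.

For (d), put $\psi(n)=\sum_{\den\alpha=n}|\sum_{y\le X}e(\alpha y^4)|^4$. Then $\#\{q\mid G\}=q^{-1}\sum_{n\mid q}\psi(n)$. Hence our sum is $\ll\sum_{n\le2X^2}\psi(n)/n$, which in turn is $\ll\sum_{q\sim2X^2}\#\{q\mid G\}$. The zeros of $G$ contribute $O(X^4)$ to the last sum. If $|G|=qu\neq0$, then $u<q$ and $(q+u)^2-(q-u)^2=4|G|$. It remains to quote Robert's theorem \cite{Rob}, as sharpened in \cite[Remark 2]{KT} and \cite{BT}: the number of solutions in positive integers of
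\[
x^2+4y^4+4z^4=x'^2+4y'^4+4z'^4\le N,\qquad x\ne x',
\]
is $O(N(\log\log N)^C)$.
\end{proof}

We now define the set in which $y$ and $z$ will lie. Fix a large constant $C_0$, and let $s$ be least with $E^{2^s}\ge\LL^{C_0}$, so that $s\ll\log\log\ell$. For $0\le i\le s$ let $\PP_i$ be the set of primes in $(E^{2^i},E^{2^i+1}]$. These sets are disjoint; let $\PP$ be their union. Put
\[
\YY=\{p_0p_1\cdots p_s\,t:\ p_i\in\PP_i,\ t\ge1\text{ has no prime factor in }\PP\}.
\]
Since $\sum_{p\in\PP_i}p^{-1}\asymp2^{-i}$, we have
\begin{equation}\label{rho}
\rho:=\prod_{i=0}^s\Big(\sum_{p\in\PP_i}\frac1p\Big)\prod_{p\in\PP}\Big(1-\frac1p\Big)=e^{-O(s^2)}=\ell^{-o(1)}.
\end{equation}
A modulus $q\le E$ has no prime factor in $\PP$, and all primes in $\PP$ are $\LL^{O(1)}$. Apply the fundamental lemma of the sieve \cite[Chapter 6]{IK} to $t$, with level $B^{1/2}$, and sum over the $p_i$. This gives, for $q\le E$, $X\le TB$ and any $n$,
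\begin{equation}\label{equi}
\#\{y\in\YY:\ y\le X,\ y\equiv n\ (\mathrm{mod}\ q)\}=\rho X/q+O(Be^{-\sqrt\LL}).
\end{equation}

\section{Local densities}\label{local}

For large $p$ each surface $F=k$ has a smooth point modulo $p$, so $F(\Z_p^3)=\Z_p$. For every $p$ the set $F(\Z_p^3)$ has non-empty interior. Thus the admissible integers contain a progression. Put
\[
\delta_m(k)=m^{-2}\#\{(x,y,z)\bmod m:\ F\equiv k\},\qquad
A(q)=\sum_{\den\alpha=q}|\s_2(a\alpha)\s_4(b\alpha)\s_4(c\alpha)|^2 .
\]
By Parseval's identity,
\begin{equation}\label{pars}
\frac1m\sum_{k\bmod m}\delta_m(k)^2=\sum_{q\mid m}A(q).
\end{equation}
The function $A$ is multiplicative, and \eqref{gauss} gives $A(p)\ll p^{-2}$ and $A(p^j)\ll p^{-j}$. Hence $\sum_qA(q)<\infty$.

\begin{lemma}\label{lower}
Given $\ve>0$ there is $\eta>0$ such that, for $m=M!$ with $M$ large enough, the admissible $k$'s with $\delta_m(k)<\eta$ have upper density at most $\ve$.
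\end{lemma}

\begin{proof}
Regard $\delta_m$ as a function on $\widehat\Z$ with Haar measure. By \eqref{pars}, $(\delta_{M!})$ is a martingale bounded in $L^2$. It converges almost everywhere to $\mathfrak S=\prod_p\sigma_p$, where $\sigma_p=\lim_j\delta_{p^j}$. The $\sigma_p$ are independent, with mean $1$ and variance $O(p^{-2})$. So $\sum(\sigma_p-1)$ and $\sum(\sigma_p-1)^2$ converge almost everywhere, and almost everywhere $\mathfrak S$ vanishes only if some factor does. If $k\in F(\Z_p^3)$ is non-zero, the surface $F=k$ is smooth and $\sigma_p(k)>0$. Thus $\mathfrak S>0$ almost everywhere on $F(\widehat\Z^3)$.

The $k$'s in question lie in the periodic set $\{0<\delta_m<\eta\}$, and the sets $\{\delta_{M!}>0\}$ decrease to $F(\widehat\Z^3)$. The upper limit of the measure of this periodic set is therefore at most the measure of $F(\widehat\Z^3)\cap\{\mathfrak S\le\eta\}$, which tends to $0$ with $\eta$.
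\end{proof}

\section{Failures of the Hasse principle}

We prove Theorem \ref{main}(i). The equation is
\begin{equation}\label{fail}
x^2+(2y^2)^2=(z^2-t)(z^2+t).
\end{equation}
It is soluble in $\Z_p$ for $p\equiv1\pmod4$, with $y=z=0$. For $p\equiv3\pmod4$ take $x=y=0$ and $z^2=\pm t$. For $p=2$ take $x=2$, $y=1$, and note that $t^2+8\equiv1\pmod{16}$ is a fourth power.

Suppose there is an integral solution. If $z$ is even, the right side of \eqref{fail} is $3$ modulo $4$, which is impossible. If $z$ is odd, then $z^2+t\equiv6\pmod8$, so some prime $p\equiv3\pmod 4$ divides $z^2+t$ to an odd power. Since $p\nmid2t$, it does not divide $z^2-t$. The right side is then not a sum of two squares. \qed

\section{Quartic Weyl sums at rational points}\label{weyl}

A \emph{Weyl sum of length $X$} is a sum $h(\alpha)=\sum_{1\le y\le X}c_ye(\alpha y^4)$ with $|c_y|\le1$. For any function $f$ on $\mathbb Q/\Z$ put
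\[
\MM_Q(f)=\frac1Q\sum_{\den\alpha\sim Q}|f(\alpha)|^4 .
\]
If $h$ has length $X$, $m\ge1$ and $Q\le X^2$, then
\begin{equation}\label{base}
\MM_Q\big(h(m^4\,\cdot)\big)\ll\tau(m^4)X^4(\log\log X)^C .
\end{equation}
Indeed $\sum_{q\alpha=0}|h(m^4\alpha)|^4\le q\,\#\{\y:q\mid m^4G\}$ with $b=c=1$, and we apply Lemma \ref{counts}(d) for each value of $(q,m^4)$.

\subsection{Dilation by primes}

\begin{lemma}\label{dil}
Let $h$ have length $X$, and let $f(\alpha)=\sum_{p\sim P}f_p\,h(p^4\alpha)$ with $|f_p|\le1$. Suppose that $3\le Q\le X^2$, $H\ge100\log Q$ and $P\ge H^{24}$. Then
\[
\MM_Q(f)\ll(PX)^4\Big(\frac{(\log\log X)^C}{H^{2}}+\frac{H^3}{Q^{1/5}}+\frac{H^3Q(\log X)^C}{X^{2}}\Big).
\]
\end{lemma}

\begin{proof}
Each $q\sim Q$ has at most $H$ prime factors. By H\"older's inequality and \eqref{base}, the terms with $p\mid q$ contribute $O(H^3PX^4(\log\log X)^C)$, which is acceptable. For the rest, let $r$ run over $(\Z/q)^\times$. The Cauchy--Schwarz inequality and Parseval's identity give
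\[
\sum_r\Big|\sum_{p\nmid q}f_p\,h\Big(\frac{p^4r}q\Big)\Big|^4\le\frac{P^2}{\varphi(q)}\sum_{\chi\bmod q}\Big|\sum_{p\sim P}\chi(p)^4\Big|^2\Big|\sum_r\chi(r)\Big|h\Big(\frac rq\Big)\Big|^2\Big|^2 .
\]
Call $\chi$ \emph{bad} if the sum over $p$ exceeds $P/H$ in modulus. The other characters contribute at most $P^4H^{-2}\sum_r|h(r/q)|^4$, which is acceptable by \eqref{base}.

Let $n(q)$ be the number of bad characters, and put $N(q)=\#\{y,y'\le X:\ q\mid y^4-y'^4\}$. As $\sum_r|h(r/q)|^2\le qN(q)$, the bad characters contribute to $\MM_Q(f)$ an amount
\begin{equation}\label{bad}
\ll P^4\sum_{q\sim Q}\tau(q)\,n(q)N(q)^2 .
\end{equation}

Let $n^*(d)$ be the number of primitive characters $\xi$ of conductor $d$ with $|\sum_{p\sim P}\xi(p)|>P/2H$. The map $\chi\mapsto\chi^4$ is at most $2\tau(q)^2$ to one, so $n(q)\le2\tau(q)^2\sum_{d\mid q}n^*(d)$. For $R\le2Q$ let $j\ge1$ be least with $(2P)^j\ge R^2$; then $j\le H/8$. The large sieve \cite[Theorem 7.13]{IK}, applied to the $j$-th power of the prime sum, gives
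\[
(P/2H)^{2j}\sum_{d\le R}n^*(d)\le2(2P)^jj!\,P^j .
\]
Therefore
\begin{equation}\label{nstar}
\sum_{d\le R}n^*(d)\le2(8jH^2)^j\le2H^{3j}\le2H^3R^{1/4}.
\end{equation}

To bound $N(q)$, sort the pairs by $g=(y,y')$. Given $y'/g$, the integer $y/g$ lies in at most $2\tau(q)^2$ classes modulo $q/(q,g^4)$. Writing $q_2$ for the squarefull part of $q$, we get
\[
N(q)\ll\tau(q)^2\sum_{g\le X}\Big(\frac{X^2(q,g^4)}{g^2q}+\frac Xg\Big)\ll\tau(q)^C\Big(\frac{X^2q_2^{1/2}}q+X\log X\Big).
\]
Insert this in \eqref{bad}. For the first term we use $n(q)\ll H^3\tau(q)^2q^{1/4}$ and the convergence of $\sum_q\tau(q)^Cq_2\,q^{1/5+1/4-2}$. For the second we note that \eqref{nstar} gives $\sum_{q\sim Q}\tau(q)^Cn(q)\ll H^3Q(\log X)^{C'}$. The lemma follows.
\end{proof}

\subsection{Large values}

Put $\Theta(\lambda)=\exp(\eta_0\log\lambda/\log\log\lambda)$, where $\eta_0>0$ is a small absolute constant.

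\begin{lemma}\label{large}
Let $h$ have length $X$, and let $16\le\lambda\le X^{1/10}$. Then $h=h^\flat+h^\sharp$, where $|h^\flat|^2\ll\lambda X$ everywhere and, for all $Q\ge1$,
\[
\sum_{\den\alpha\le Q}|h^\sharp(\alpha)|^4\ll(X^4+Q^2)X^2/\Theta(\lambda).
\]
\end{lemma}

\begin{proof}
Let $N\le\lambda/2$ be the product of the primes $p\equiv3\pmod4$ with $14<p\le\frac12\log\lambda$. Let $h_n$ be the part of $h$ with $y^4\equiv n\pmod N$, and put $S=\sum_n|h_n|^2$. This function has period $1/N$. Write $S=\sum|c_y|^2+U$.

A non-zero residue modulo an odd prime $p$ is a difference of two squares (counted as residues) in at most $(p+3)/4$ ways. So for coefficients $\gamma_n$ supported on the squares modulo $p$, the Cauchy--Schwarz inequality gives
\[
\frac1p\sum_{j\bmod p}\Big|\sum_n\gamma_ne\Big(\frac{jn}p\Big)\Big|^4=\sum_{d\bmod p}\Big|\sum_{n-n'\equiv d}\gamma_n\overline{\gamma_{n'}}\Big|^2\le\frac{p+7}4\Big(\sum_n|\gamma_n|^2\Big)^2 .
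\]
By the Chinese remainder theorem and Minkowski's inequality these bounds multiply, so that
\begin{equation}\label{coset}
\frac1N\sum_{j\bmod N}|h(\alpha+j/N)|^4\le S(\alpha)^2\prod_{p\mid N}\frac{p+7}4 .
\end{equation}
Next, $\int_0^1U^2$ is at most the number of solutions of $y_1^4-y_2^4=y_3^4-y_4^4\ne0$ with $y_1\equiv\pm y_2$ modulo each $p\mid N$. By Lemma \ref{counts}(c), this is $\ll X^2\prod_{p\mid N}(2/p)+X^{9/5}$.

Let $\mathcal E=\{|h|^2>\lambda X\}$. Since $|h|^2\le NS$, this set lies in $\{S>2X\}$, on which $S\le2U$. The latter set has period $1/N$. Integrating \eqref{coset} over it, we find
\[
\int_{\mathcal E}|h|^4\ll X^2\prod_{p\mid N}\frac{p+7}{2p}+NX^{9/5}\ll X^2(3/4)^{\omega(N)}+X^{19/10}\ll X^2/\Theta(\lambda).
\]

Let $\mathcal K(\alpha)\ll X^4(1+X^4\|\alpha\|)^{-2}$ be a de la Vall\'ee Poussin kernel with $h*\mathcal K=h$. Put $h^\sharp=(h1_{\mathcal E})*\mathcal K$ and $h^\flat=h-h^\sharp$. The bound for $h^\flat$ is clear. The bound for $h^\sharp$ follows from H\"older's inequality, because $\sum_{\den\alpha\le Q}|\mathcal K(\alpha-\alpha')|\ll X^4+Q^2$ for all $\alpha'$.
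\end{proof}

\subsection{Denominators up to $D$}

Cut each $\PP_i$ into dyadic pieces, and choose one piece $\PP_i\cap(P_i,2P_i]$ for each $i$, with $E^{2^i}\le P_i<E^{2^i+1}$. The corresponding \emph{box} consists of the $p_0\cdots p_st\in\YY$ with $p_i$ in these pieces and $t\le TB/(P_0\cdots P_s)$. There are at most $(2\ell)^{s+1}\le T$ boxes. They are disjoint, they cover $\YY\cap[1,TB]$, and they lie in $[1,T^2B]$.

A \emph{box sum} is a Weyl sum supported on a box whose coefficients have the form $c_0(p_0)\cdots c_s(p_s)c(t)$, each factor being at most $1$ in modulus. For $I\subset\{0,\dots,s\}$ and $M=\prod_{i\in I}P_i$, a box sum can be written as
\begin{equation}\label{split}
f(\alpha)=\sum_mf_m\,h(m^4\alpha),\qquad|f_m|\le1 .
\end{equation}
Here $m=\prod_{i\in I}p_i$ takes at most $M$ values, and $h$ has length $X=T^2B/M$.

\begin{proposition}\label{level}
If $C_0$ is large enough, then every box sum $f$ satisfies
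\[
\sum_{\sqrt E<\den\alpha\le D}\frac{|f(\alpha)|^4}{\den\alpha}\ll KE^{-1/30}.
\]
\end{proposition}

\begin{proof}
We sum $\MM_Q(f)$ over dyadic $Q$ in three ranges.

For $\sqrt E\le Q\le\LL^{C_0}$, apply Lemma \ref{dil} with $I=\{0\}$ and $H=E^{1/50}$. It gives $\MM_Q(f)\ll T^9KE^{-1/25}$, and there are $O(\ell)$ values of $Q$.

For $\LL^{C_0}\le Q\le B^2/P_s^3$, apply it with $I=\{s\}$ and $H=\LL^{C_0/24}$. It gives $\MM_Q(f)\ll K\LL^{-2}$, and there are $O(\LL)$ values of $Q$.

There remain $O(\ell)$ values $Q=B^2/Z$ with $Y\le Z\le P_s^3$. For these we show that $\MM_Q(f)\ll K/E$. Choose $I$ by binary expansion, so that $\sum_{i\in I}2^i=\lfloor\log_E\sqrt Z\rfloor-s-1$. Then in \eqref{split} we have
\[
E^{-s-2}\sqrt Z\le M\le\sqrt Z,\qquad\sqrt Q\le X\le E^{s+3}\sqrt Q .
\]
First consider denominators $q$ with $\omega(q)>\ell^2$. They contribute $\ll\sum_q\#\{\y\le T^2B:q\mid G\}$, with $b=c=1$. If $G\ne0$ is divisible by such a $q$, then $\tau(|G|)\ge2^{\ell^2}$. By Lemma \ref{counts}(b) and (c), the contribution is $\ll2^{-\ell^2}K\LL^C+T^4K/Y$.

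Now let $q=\den\alpha$ have $\omega(q)\le\ell^2$. Decompose $h$ by Lemma \ref{large} with $\lambda=Z^{1/4}$, and write $f=f^\circ+f^\sharp+f^\flat$. Here $f^\circ$ consists of the terms of \eqref{split} with $(m,q)>1$, while $f^\sharp$ and $f^\flat$ come from the other terms. Then
\[
|f|^4\ll|f^\circ|^4+|f^\sharp|^4+|f^\flat|^2|f|^2 .
\]
At most $\ell^2M/E$ values of $m$ occur in $f^\circ$. By H\"older's inequality and \eqref{base}, the first term contributes $O(T^9KE^{-3})$.

If $(m,q)=1$, multiplication by $m^4$ permutes the fractions with denominator $q$. So the second term contributes
\[
\ll\frac{M^4X^6}{Q\,\Theta(\lambda)}\ll\frac{KE^{O(s)}}{\Theta(\lambda)}\ll\frac KE,
\]
because $\log\Theta(\lambda)\gg\ell/(\log\ell)^3$ while $s\log E\ll\ell\log\log\ell/(\log\ell)^4$.

Finally $|f^\flat|^2\ll M^2\lambda X\le\lambda\sqrt Z\,T^2B$. By the divisor bound,
\[
\frac1Q\sum_{\den\alpha\sim Q}|f(\alpha)|^2\ll\sum_{q\sim Q}\#\{y,y'\le T^2B:\ q\mid y^4-y'^4\}\ll T^2BQ .
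\]
So the third term contributes $O(T^4KZ^{-1/4})$, which is also $O(K/E)$.
\end{proof}

\section{Proof of Theorem \ref{main}(ii)}

Since the signs are mixed, $F$ has a real zero with positive coordinates. Fix a smooth $V\ge0$, compactly supported in the open positive octant and positive at that zero. Fix a smooth $\Phi\ge0$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. With $J=\lfloor\frac1{20}\log T\rfloor$, put
\[
\Omega(t_1,t_2,t_3)=\Phi\big(F(t_1,t_2,t_3)\big)\sum_{J<j\le2J}V(4^{-j}t_1,2^{-j}t_2,2^{-j}t_3).
\]
Then $\Omega\ll1$. Let $\sigma$ and $\sigma_V$ be the densities of the images under $F$ of $\Omega\,d\mathbf t$ and $V\,d\mathbf t$. The function $\sigma_V$ is smooth, with $\sigma_V(0)>0$. Because $F$ is critical, $\sigma(\kappa)=\Phi(\kappa)\sum_j\sigma_V(16^{-j}\kappa)$. Hence $\sigma\ll J$ everywhere and $\sigma\gg J$ on $[-1,1]$. Define
\[
R(k)=\sum_{\substack{F(x,y,z)=k\\ x\in\Z,\ y,z\in\YY}}\Omega\Big(\frac x{B^2},\frac yB,\frac zB\Big).
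\]

We change variables in $\sum_kR(k)^2$. The equation $F(x,y_1,y_2)=F(x',y_3,y_4)$ reads $a(x'^2-x^2)=G(\y)$. With $v=x+x'$ we have $x'-x=G/av$. So $x$ and $x'$ are integers exactly when
\begin{equation}\label{star}
av\mid G\ \text{ and }\ G/av\equiv v\ (\mathrm{mod}\ 2),\qquad\text{that is,}\qquad 2av\mid G+av^2 .
\end{equation}
Put
\[
\Psi(u,\mathbf t)=\Omega\Big(\frac u2-\frac{G(\mathbf t)}{2au},t_1,t_2\Big)\,\Omega\Big(\frac u2+\frac{G(\mathbf t)}{2au},t_3,t_4\Big).
\]
This is supported in $[1,T]^5$, and each of its derivatives is $\ll T^{O(1)}$. For $Z\ge1$ let
\[
\Sigma(Z)=\sum_{\y\in\YY^4}\ \sum_{v\ \text{satisfying}\ \eqref{star}}\Psi\Big(\frac{Zv}{B^2},\frac\y B\Big).
\]
Then $\sum_kR(k)^2=\Sigma(1)$. We evaluate $\Sigma(Y^2)$, in which the moduli are below $D$, and then compare the two sums.

\subsection{The shifted sum}

\begin{lemma}\label{shifted}
$\displaystyle\Sigma(Y^2)=\rho^4K\int\sigma^2\cdot\sum_{q\le E}A(q)+o(K)$.
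\end{lemma}

\begin{proof}
Put $\mathcal G_u(\alpha)=\sum_{\y\in\YY^4}\Psi(u,\y/B)e(\alpha G(\y))$. Detecting \eqref{star} by additive characters gives
\[
\Sigma(Y^2)=\sum_v\frac1{2|a|v}\sum_{2av\alpha=0}e(\alpha av^2)\,\mathcal G_{Y^2v/B^2}(\alpha).
\]
Here $B^2/Y^2\le v\le TB^2/Y^2$, so that $\den\alpha\le D$. For fixed $\alpha$, the sum of $1/v$ over the $v$ that occur is $O(\ell/\den\alpha)$.

By Mellin inversion, $\Psi(u,\mathbf t)=\int\Psi^*(u,\boldsymbol\theta)\prod_jt_j^{i\theta_j}\,d\boldsymbol\theta$ with $\int\sup_u|\Psi^*|\,d\boldsymbol\theta\ll T^{O(1)}$. After splitting $\YY$ into boxes, $\mathcal G_u(\alpha)$ becomes a combination of products of four box sums, evaluated at $\pm b\alpha$ and $\pm c\alpha$. Multiplication by $b$ or $c$ is boundedly many to one and changes denominators by a bounded factor. So by H\"older's inequality and Proposition \ref{level}, the terms with $\den\alpha>E$ contribute $O(T^{O(1)}KE^{-1/30})=o(K)$.

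If $q=\den\alpha\le E$, then \eqref{equi} and partial summation give
\[
\mathcal G_u(\alpha)=\rho^4K\,|\s_4(b\alpha)\s_4(c\alpha)|^2\int\Psi(u,\mathbf t)\,d\mathbf t+O(K/\LL).
\]
The function $1_{2av\alpha=0}\,e(\alpha av^2)$ is the mean over $x\bmod q$ of $e(a\alpha((v-x)^2-x^2))$. As a function of $v$ it therefore has period $q$ and mean $|\s_2(a\alpha)|^2$. We now sum over $v$. It remains to note that, on undoing the change of variables,
\[
\iint\Psi(u,\mathbf t)\,\frac{du\,d\mathbf t}{2|a|u}=\int\sigma^2 .\qedhere
\]
\end{proof}

\subsection{Moving the divisors}

Put $\beta=10^{-3}$ and $w_i=\exp(\LL^{i\beta})$. Call $d$ \emph{regular} if
\begin{enumerate}[label=(R\arabic*)]
\item $\tau(d)\le\LL^2$;
\item the part of $d$ made of primes outside $(w_1,w_{999}]$ has at most $\LL^{3\beta}$ divisors;
\item $d$ has at least $(1-\beta)\beta\ell$ distinct prime factors in $(w_i,w_{i+1}]$, for each $1\le i\le998$.
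\end{enumerate}
For $B\le X\le K$, the number of irregular $d\le X$ is $O(X\LL^{-\delta})$, where $\delta=\beta^3/2$. For (R1) and (R2) this is Markov's inequality, the two means being $O(\LL)$ and $O(\LL^{2\beta})$. For (R3), let $\omega_i(d)$ be the number of primes in question. Then $\sum_{d\le X}(1-\beta)^{\omega_i(d)}\ll X\LL^{-\beta^2}$ by \cite[Theorem 01]{HT}, and $\beta+(1-\beta)\log(1-\beta)\ge\beta^2/2$.

\begin{lemma}\label{irr}
Fix $C_1$, and let $\mathcal D$ be the set of irregular integers in $[B^2\LL^{-C_1},B^2Y^3]$. Then
\[
\sum_{d\in\mathcal D}\#\{\y\in(\YY\cap[1,TB])^4:\ d\mid G(\y)\}=o(K).
\]
\end{lemma}

\begin{proof}
Let $f$ be the Weyl sum with coefficients $1$ on the union of the boxes. It has length $T^2B$. Our sum is at most
\[
\sum_{d\in\mathcal D}\frac1d\sum_{d\alpha=0}\big(|f(b\alpha)|^4+|f(c\alpha)|^4\big).
\]
Since $\sum_{d\in\mathcal D}1/d\ll\ell\LL^{-\delta}$, the terms with $\den\alpha\le E$ give $O(E^2T^8K\ell\LL^{-\delta})$. For any $\alpha$, the sum of $1/d$ over the $d$ that occur is $O(\ell/\den\alpha)$. By Proposition \ref{level}, the terms with $E<\den\alpha\le D$ therefore give $O(\ell T^4KE^{-1/30})$.

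The number of remaining $\alpha$ is at most $\sum_{d\in\mathcal D}d\ll KY^6\LL^{-\delta}$, and their denominators lie in $(D,B^2Y^3]$. By Lemma \ref{large} with $\lambda=\LL^{\delta/4}$, they give
\[
\ll\frac\ell D\,KY^6T^4B^2\Big(\frac{\lambda^2}{\LL^{\delta}}+\frac1{\Theta(\lambda)}\Big)\ll KY^8\Big(\LL^{-\delta/2}+\frac1{\Theta(\lambda)}\Big).
\]
This is $o(K)$, as $\log\Theta(\lambda)\gg\ell/\log\ell$.
\end{proof}

\begin{lemma}\label{move}
$\Sigma(1)=\Sigma(Y^2)+O(KJ)$.
\end{lemma}

\begin{proof}
We sort the $\y$ according to the value of $G=G(\y)$.

\smallskip\noindent\emph{Case 1: $G=0$.} By Lemma \ref{counts}(c), these terms contribute $O(T^3K/Y^2)$ to $\Sigma(Y^2)$. In $\Sigma(1)$ they are the terms with $x=x'$. Those for which the terms of $G$ do not cancel in pairs contribute $O((TB)^{9/5}TB^2)=o(K)$. On the support of $\Omega$ we have $|F|\le2K<|a|x^2$, so that $by_1^4+cy_2^4\ne0$. Each $(x,y_1,y_2)$ therefore has at most two partners $(y_3,y_4)$ for which the terms do cancel in pairs. These contribute $\ll\sum_{x,y,z}\Omega(x/B^2,y/B,z/B)\ll KJ$.

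\smallskip\noindent\emph{Case 2: $0<|G|\le K\LL^{-C_1}$.} Fixing three of the variables shows that there are $O(T^3K\LL^{-C_1/4})$ such $\y$. Each contributes $O(\tau(|G|))$ to either sum. By the Cauchy--Schwarz inequality and Lemma \ref{counts}(b), the total is $o(K)$ if $C_1$ is large.

\smallskip\noindent\emph{Case 3: $|G|>K\LL^{-C_1}$, and $|G|$ is not a product of two regular integers.} For each $v$ occurring in either sum, both $v$ and $|G|/v$ lie in $[B^2\LL^{-C_1-1},B^2Y^3]$, and one of them is irregular. By Lemma \ref{irr} the total is $o(K)$.

\smallskip\noindent\emph{Case 4: $|G|>K\LL^{-C_1}$, and $|G|$ is a product of two regular integers.} Write $|G|=gn$, where $g$ is the part made of primes in $(w_1,w_{999}]$. Then $\tau(|G|)\le\LL^4$ and $\tau(n)\le\LL^{6\beta}$. By Lemma \ref{counts}(a), the $\y$ for which $g$ is not squarefree contribute $O(T^4K\LL^4/w_1)=o(K)$. So assume that $g$ is squarefree. Then the number $n_i$ of its prime factors in $(w_i,w_{i+1}]$ satisfies
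\begin{equation}\label{ni}
2(1-\beta)\beta\ell\le n_i\ll\ell\qquad(1\le i\le998).
\end{equation}

Fix $\y$, and put $U(\xi)=\Psi(e^\xi/B^2,\y/B)$ and $\Delta=2\log Y$. The contribution of $\y$ to $\Sigma(Y^2)-\Sigma(1)$ is the sum of $U(\log v+\Delta)-U(\log v)$ over the $v$ satisfying \eqref{star}. Write $v=dv'$ with $d\mid g$ and $v'\mid n$. Since $g$ is coprime to $2an$, condition \eqref{star} depends only on $v'$, so we may sum freely over $d\mid g$.

Let $W(\xi)=\frac12e^{-|\xi|}$, the fundamental solution of $1-\partial^2$. Then $U=U_0*W*W$, where $U_0=(1-\partial^2)^2U$ has $\|U_0\|_1\ll T^{O(1)}$. Hence the contribution of $\y$ is
\[
\ll T^{O(1)}\LL^{6\beta}\,\tau(g)\,\mathfrak D(g),\qquad\mathfrak D(g)=\|\nu_g*W*W_\Delta\|_\infty .
\]
Here $\nu_g$ is the uniform probability measure on $\{\log d:d\mid g\}$, and $W_\Delta(\xi)=W(\xi+\Delta)-W(\xi)$.

By \eqref{ni} we have $g=B^{o(1)}$. We apply the upper bound sieve \cite[Chapter 6]{IK} to the primes in $(w_1,w_{999}]$ not dividing $g$, with the densities in Lemma \ref{counts}(a). It shows that a given $g$ arises from $\ll(TB)^4g^{-1}\log w_1/\log w_{999}$ vectors $\y\in[1,TB]^4$.

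Put $\lambda_i=\sum_{w_i<p\le w_{i+1}}p^{-1}$. Summing over $g$ according to the numbers $n_i$, Lemma \ref{random} gives
\[
\sum_g\frac{\tau(g)\mathfrak D(g)}g\ll\LL^{-1.03}\sum_{(n_i)}\prod_i\frac{(2\lambda_i)^{n_i}}{n_i!}\ll\LL^{-1.03}\Big(\frac{\log w_{999}}{\log w_1}\Big)^2 .
\]
So Case 4 contributes $\ll T^{O(1)}K\LL^{0.006+0.998-1.03}=o(K)$.
\end{proof}

\subsection{The variance}

\begin{proposition}\label{var}
Fix $m\ge1$. For $K$ large in terms of $m$,
\[
\sum_k\Big(R(k)-\rho^2\sigma(k/K)\,\delta_m(k)\Big)^2\ll KJ+\rho^4KJ^2\sum_{q\nmid m}A(q),
\]
with an implied constant independent of $m$.
\end{proposition}

\begin{proof}
Put $\mathfrak I=K\int\sigma^2\cdot\sum_{q\mid m}A(q)$. By \eqref{pars} we have $\sum_k\sigma(k/K)^2\delta_m(k)^2=\mathfrak I+o(K)$. The mean of $\delta_m(F(x,y,z))$ over $(\Z/m)^3$ is also given by \eqref{pars}, and $\int\Omega\cdot(\sigma\circ F)=\int\sigma^2$. So \eqref{equi} gives
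\[
\sum_kR(k)\,\sigma(k/K)\,\delta_m(k)=\rho^2\mathfrak I+o(K).
\]
Now expand the square and use Lemmas \ref{shifted} and \ref{move}.
\end{proof}

Given $\ve>0$, take $\eta$ from Lemma \ref{lower}. Then fix $m=M!$ so large that the lemma applies and $\sum_{q\nmid m}A(q)<\ve\eta^2$. By Proposition \ref{var}, the number of $|k|\le K$ with $\delta_m(k)\ge\eta$ and $R(k)<\frac12\eta\rho^2\sigma(k/K)$ is
\[
\ll\frac K{\eta^2\rho^4J}+\ve K .
\]
We have $J\asymp\ell/(\log\ell)^5$, so the first term is $o(K)$ by \eqref{rho}. Thus all but $O(\ve K)$ of the admissible $|k|\le K$ satisfy $R(k)\gg\eta\rho^2J=\ell^{1-o(1)}$. Since $\Omega\ll1$ and $\ve$ is arbitrary, Theorem \ref{main}(ii) follows. \qed

\appendix
\section{Divisors of integers with many prime factors}\label{app}

For a list of primes $p_1,p_2,\dots$, possibly with repetitions, let $\nu$ be the law of $\sum_j\epsilon_j\log p_j$, where the $\epsilon_j$ are independent and uniform on $\{0,1\}$. Put $\mathfrak D=\|\nu*W*W_\Delta\|_\infty$. For distinct primes with product $g$ this is $\mathfrak D(g)$. We call $(w_i,w_{i+1}]$ the $i$-th \emph{block}, and note that $\lambda_i=\beta\ell+O(1)$.

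\begin{lemma}\label{random}
Let the $n_i$ satisfy \eqref{ni}, and let $0\le\Delta\le\ell$. For each $i$ choose $n_i$ primes from the $i$-th block, all independently, with $p$ having probability $1/(p\lambda_i)$. Then $\mathbb E\,\mathfrak D\ll\LL^{-1.03}$.
\end{lemma}

\begin{proof}
Put $\gamma=2(1-\beta)\log2>1.384$, so that $2^{-n_i}\le\LL^{-\gamma\beta}$. Write $\nu=\nu_1*\nu_2$, where $\nu_1$ comes from the blocks $i<250$ and $\nu_2$ from the others. Put $F_1=\nu_1*W_\Delta$, $F_2=\nu_2*W$ and $q=100$. Since $|F_1|\le1$, H\"older's inequality gives $\mathfrak D\le\|F_1\|_1^{0.99}\|F_2\|_q$. The two factors are independent, so it suffices to prove that
\begin{equation}\label{two}
\mathbb E\|F_1\|_1\ll\LL^{-0.045},\qquad\mathbb E\|F_2\|_q^q\ll\ell^{q}\LL^{-0.998(q-1)} .
\end{equation}
Indeed $0.99(0.045+0.998)>1.032$.

\smallskip\noindent\emph{The small primes.} By Plancherel's theorem,
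\[
\|F_1\|_2^2\ll\ell^2\int\frac{t^2}{(1+t^2)^2}\prod_p\cos^2\Big(\frac{t\log p}2\Big)\,dt,
\]
the product being over the chosen primes. The ranges $|t|\le\LL^{-1/4}$ and $|t|>\LL$ contribute $O(\ell^2\LL^{-3/4})$. For any other $t$, let $j\ge1$ be least with $|t|\ge\LL^{-j\beta}$. For $i\ge j$, the prime number theorem with its classical error term shows that the sum of $\cos(t\log p)/p$ over the $i$-th block is
\[
\int_{\log w_i}^{\log w_{i+1}}\cos(t\xi)\frac{d\xi}\xi+O(1)\ll1 .
\]
Each factor from such a block thus has mean $\frac12+O(1/\ell)$, and the product has mean $O(\LL^{-\gamma(1/4-j\beta)})$. As $\min(1,t^2)\LL^{\gamma j\beta}\le\LL^{2\beta}$, we obtain $\mathbb E\|F_1\|_2^2\ll\ell^2\LL^{2\beta-\gamma/4}$.

Outside an interval of length $O(\ell\LL^{1/4})$, the integral of $|F_1|$ is $O(1/\LL)$. By the Cauchy--Schwarz inequality,
\[
\mathbb E\|F_1\|_1\ll\ell^{3/2}\LL^{\beta+(1-\gamma)/8}+\LL^{-1}\ll\LL^{-0.045}.
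\]

\smallskip\noindent\emph{The large primes.} The function $W$ is dominated by a convergent sum of translates of $1_{[0,1]}$. So $\|F_2\|_q^q$ is bounded by a constant times the probability that $q$ independent samples from $\nu_2$ lie within $1$ of each other.

List the primes as $p_1,\dots,p_n$, the blocks being taken in decreasing order. The vector of samples is $\sum_j(\log p_j)\,\mathbf e_j$, where the $\mathbf e_j$ are independent and uniform on $\{0,1\}^q$. We must bound the probability that it lies within $O(1)$ of the line spanned by $\mathbf 1=(1,\dots,1)$.

Let $j_1<\dots<j_r$ be the indices at which the span of $\mathbf1,\mathbf e_1,\dots,\mathbf e_j$ grows, so that $r\le q-1$. Put $j_u=n+1$ for $r<u\le q-1$. There are $O(\ell^{q-1})$ such patterns. A subspace of dimension $d$ contains at most $2^d$ points of $\{0,1\}^q$ \cite{Odl}. So at any other index $j$, the conditional probability that the span does not grow is at most $2^{-\#\{u:\,j_u>j\}}$. A given pattern therefore has probability $\ll\prod_{u=1}^{q-1}2^{-j_u}$.

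Now fix all the $\mathbf e_j$, and all the primes except $p_{j_1},\dots,p_{j_r}$. The vectors $\mathbf e_{j_u}$ are linearly independent modulo $\mathbf1$, so each $\log p_{j_u}$ is confined to an interval of length $O(1)$. If $p_{j_u}$ is drawn from the $i$-th block, this has probability $O(\LL^{-i\beta})$. All primes from later blocks precede $p_{j_u}$ in our list, so $2^{-j_u}\le\LL^{-\gamma\beta(998-i)}$. Each $u\le r$ thus contributes a factor $O(\LL^{-0.998})$. Each $u>r$ contributes at most $2^{-n}\le\LL^{-0.749\gamma}\le\LL^{-1}$. This proves the second bound in \eqref{two}.
\end{proof}

\end{document}
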